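# A short proof of the linear Hadwiger theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Norin and Steiner proved that graphs with no $K_t$ minor are $O(t)$-colourable. We give a proof of about two pages, which uses neither a reduction to small graphs nor a colouring theorem for small graphs. The new ingredient is a splitting lemma: every graph $G$ contains $r$ disjoint subgraphs, each of chromatic number at least $\chi(G)/2-O(\chi_f(G)\log r)$. Together with the Reed–Seymour bound on $\chi_f$ and standard connectivity results, it shows that tripling the order of a clique minor only requires doubling the chromatic number, up to a linear error.

## 1. Introduction

Let $h(G)$ be the largest $t$ such that the graph $G$ has a $K_t$ minor. We give a new proof of the main theorem of Norin and Steiner [13], with an explicit constant.

**Theorem 1.** *Every graph $G$ satisfies $\chi(G)\le 10^4\,h(G)$.*

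### Previous results

Hadwiger [7] conjectured that $\chi\le h$; this was recently disproved by OpenAI [14]. Reed and Seymour [17] proved that the fractional chromatic number satisfies $\chi_f\le 2h$. For $\chi$ itself, the main upper bounds before [13] were:

- $O(h\sqrt{\log h})$, by Kostochka [9] and Thomason [20];
- $h(\log h)^{1/4+o(1)}$, by Norin, Postle and Song [12];
- $O(h\log\log h)$, by Delcourt and Postle [2], who also reduced the linear bound to graphs with $O(h\log^4h)$ vertices;
- $O(h\log\log\log h)$, by Liu and Luo [10].

Norin and Steiner proved $\chi=O(h)$, with a constant they estimate at $10^{100}$. Their proof, found by GPT-6 Astra, colours very small graphs using linear programming and a quantitative nibble. It then enlarges the range of orders by a bootstrap argument and applies the Delcourt–Postle reduction.

OpenAI [15] proved a linear bound for list colouring, and Gu and Xu [6] gave a shorter proof of it. Postle and Wood [16] optimised the approach of [15] to obtain $\chi\le 200h$, in a paper of about 90 pages whose arXiv listing now announces $30h$.

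All these proofs of the linear bound have three substantial parts, either proved or imported from [2]:

1. a colouring theorem for small graphs, proved by a multi-round random process;
2. a separability theorem, which uses part 1 and builds a clique minor in rounds unless there are two disjoint subgraphs retaining almost all of the (list) chromatic number;
3. a recursive construction of "woven" subgraphs.

The shortest previous route to $\chi=O(h)$ that we know combines the small-graph lemma of [6] with the reduction of [2].

### What is new

We remove parts 1 and 2. They are replaced by Lemma 2, which holds for all graphs and follows from one first-moment calculation.

Lemma 2 loses half of the chromatic number, but this factor does not depend on the number of pieces. We can therefore take enough pieces to triple the order of a clique minor. If $f(t)$ is the least chromatic number that forces a $K_t$ minor, we obtain
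$$f(12s)\le 2f(4s)+O(s).$$
Since $2<3$, this gives $f(t)=O(t)$.

Part 3 also becomes simpler (Lemma 3). We choose the long connecting paths before the small clique minors, so we need no woven subgraphs, and the induction is on the colouring bound itself.

Apart from Menger's theorem and the $K_4$ case of Hadwiger's conjecture, we use four published results, stated in Section 2. Norin and Steiner quote all four as well, two of them with other constants. We use no concentration inequality, no theorem on small dense subgraphs, and not even the Kostochka–Thomason bound. We do not improve the constant of [16], and we do not treat list colouring.

### Sources of the ideas

The proof of Lemma 2 adapts Feige's rounding method for subadditive utility functions [4], in which sets label the edges of an auxiliary graph and conflicts are resolved by orienting forests. Independent copies of the set left uncovered by random independent sets are used for small graphs in [15, 6], building on the sampling in [10]. Assembling a clique minor from smaller ones, one for each pair of blocks of labels, goes back to [12]. The linked hub, the use of induced paths, and the doubling of paths before applying Menger's theorem are taken from [2].

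## 2. Standard tools

Graphs are finite and simple, and "disjoint" means vertex-disjoint. For $A\subseteq V(G)$ we write $\chi(A)=\chi(G[A])$, with $\chi(\emptyset)=0$. Using separate palettes gives
$$\chi(A\cup B)\le\chi(A)+\chi(B).\tag{1}$$

The *fractional chromatic number* $\chi_f(G)$ is the least $q$ for which some random independent set of $G$ contains each vertex with probability at least $1/q$.

A *$K_a$ model* consists of $a$ disjoint connected subgraphs, called *branch sets*, with an edge between every two. A graph has a $K_a$ minor exactly when it has a $K_a$ model. The model is *rooted* at a set $Z$ of $a$ vertices if each branch set contains exactly one vertex of $Z$.

An *$A$–$B$ path* meets $A$ exactly in its first vertex and $B$ exactly in its last. Menger's theorem says that the maximum number of disjoint $A$–$B$ paths equals the minimum size of a vertex set meeting every walk from $A$ to $B$. In particular, a $k$-connected graph has $k$ disjoint $A$–$B$ paths whenever $|A|,|B|\ge k$.

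**(A)** (Reed and Seymour [17].) *Every graph $G$ satisfies $\chi_f(G)\le 2h(G)$.*

**(B)** (Nguyen [11, Theorem 1.2], refining Girão and Narayanan [5].) *If $k\ge1$ is an integer and $\chi(G)\ge 4k$, then $G$ has a $k$-connected subgraph of chromatic number at least $\chi(G)-2k$.*

**(C)** (Kawarabayashi [8], following Robertson and Seymour [18]; see [2, Lemma 5.14].) *If $G$ is $a$-connected and has a $K_{2a}$ minor, then $G$ has a $K_a$ model rooted at any given set of $a$ vertices.*

**(D)** (Thomas and Wollan [19], refining Bollobás and Thomason [1].) *If $G$ is $10m$-connected and $u_1,v_1,\dots,u_m,v_m$ are distinct vertices, then $G$ has $m$ disjoint paths, the $i$th of which joins $u_i$ to $v_i$.*

We use (D) in the following well-known form.

**(D′)** *If $G$ is $10m$-connected and a set $Z$ of $m$ vertices is partitioned into classes, then $G$ has disjoint connected subgraphs, one containing each class.*

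To deduce this, greedily choose distinct neighbours $z'\notin Z$ for the vertices $z\in Z$. This is possible because the minimum degree is at least $10m$. In each class $\{z_1,\dots,z_p\}$, pair $z_j'$ with $z_{j+1}$, taking indices modulo $p$. Apply (D) to the resulting $m$ pairs and add the edges $zz'$.

## 3. Many disjoint subgraphs with half the chromatic number

**Lemma 2.** *Let $G$ be a graph, and let $r,\ell$ be positive integers with $\ell\ge\chi_f(G)\ln(4r)$. Then there are pairwise disjoint sets $V_1,\dots,V_r\subseteq V(G)$ such that*
$$\chi(V_i)\ge\frac{\chi(G)-\ell}{2}\qquad\text{for every } i.$$

*Proof.* Take $\ell$ independent samples of the random independent set in the definition of $\chi_f(G)$. Let $L$ be the set of vertices lying in none of them. By (1), every outcome satisfies
$$\chi(L)\ge\chi(G)-\ell,$$
while for every vertex $v$,
$$\Pr(v\in L)\le\Bigl(1-\frac1{\chi_f(G)}\Bigr)^{\ell}\le e^{-\ell/\chi_f(G)}\le\frac1{4r}.$$

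**An auxiliary graph.** Let $n=|V(G)|$ and $N=n+2r$. Form a random graph $\Gamma$ on $N$ new nodes by including each edge independently with probability $2r/N$. Label each edge $e$ with an independent copy $L_e$ of $L$. For $v\in V(G)$, let $\Gamma_v$ be the spanning subgraph of $\Gamma$ formed by the edges $e$ with $v\in L_e$.

For fixed $v$, the edges of $\Gamma_v$ appear independently, each with probability at most $\frac{2r}{N}\cdot\frac1{4r}=\frac1{2N}$. So the number $c_v$ of cycles in $\Gamma_v$ satisfies
$$\mathbb E\,c_v\le\sum_{j\ge3}N^j(2N)^{-j}<1.$$
Hence
$$\mathbb E\Bigl[\,|E(\Gamma)|-\sum_{v\in V(G)}c_v\Bigr]\ge r(N-1)-n>(r-1)N.$$
Fix an outcome attaining at least this expectation. For each cycle of each $\Gamma_v$, choose one of its edges, and delete all the chosen edges from $\Gamma$. Now $\Gamma$ has more than $(r-1)N$ edges, and every $\Gamma_v$ is a forest.

**Splitting the labels.** For each $v$ separately, root the components of $\Gamma_v$ and orient their edges away from the roots. Each node is then the head of at most one edge of $\Gamma_v$. For an edge $e$ of $\Gamma$ and an end $x$ of $e$, put
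$$L_{e,x}=\{v\in L_e:\ x\text{ is the head of }e\text{ in }\Gamma_v\}.$$
For a fixed node $x$, the sets $L_{e,x}$ are pairwise disjoint, since a vertex $v$ in two of them would make $x$ the head of two edges of $\Gamma_v$.

For each edge $e=xy$ we have $L_e=L_{e,x}\cup L_{e,y}$. By (1), we can assign $e$ to one of its ends, say $x$, so that
$$\chi(L_{e,x})\ge\frac{\chi(L_e)}2\ge\frac{\chi(G)-\ell}{2}.$$
There are more than $(r-1)N$ edges and only $N$ nodes, so some node $x$ is assigned $r$ distinct edges $e_1,\dots,e_r$. Take $V_i=L_{e_i,x}$. ∎

## 4. Tripling a clique minor

We build a $K_{12s}$ model from $\binom{12}{2}=66$ rooted $K_{2s}$ models. They are joined through one further subgraph $H_0$, the *hub*.

**Lemma 3.** *Let $s$ be a positive integer and let $k=1320s$. Suppose that $c\ge 4s$ and that every graph of chromatic number at least $c$ has a $K_{4s}$ minor. Let $G$ be a $k$-connected graph containing disjoint $k$-connected subgraphs $H_0,H_1,\dots,H_{66}$, each of chromatic number at least $c+532s$. Then $G$ has a $K_{12s}$ minor.*

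*Proof.* Throughout, $i$ ranges over $1,\dots,66$.

**Step 1: paths to the hub.** Choose sets $X_i\subseteq V(H_i)$ of size $4s$, and let $X$ be their union, so that $|X|=264s$. By Menger's theorem, $G$ has $264s$ disjoint $X$–$V(H_0)$ paths. Let $P_x$ be the one starting at $x\in X$.

By taking shortcuts, we may assume that each $P_x$ is an induced path of $G$. Let $W$ be the set of all vertices on these paths. Then $X\subseteq W$, and (1) gives $\chi(W)\le 2\cdot264s=528s$.

**Step 2: clique minors avoiding these paths.** We have $\chi(H_i-W)\ge c+4s\ge 8s$. By (B), $H_i-W$ has a $2s$-connected subgraph $J_i$ with $\chi(J_i)\ge c$. By hypothesis, $J_i$ has a $K_{4s}$ minor. In particular, it has at least $4s$ vertices.

By Menger's theorem, there are $4s$ disjoint $V(J_i)$–$X_i$ paths inside $H_i$. Let $Q_x$ be the one ending at $x\in X_i$, and let $Y_i\subseteq V(J_i)$ be the set of their first vertices. Since the $H_i$ are disjoint, all the paths $Q_x$ with $x\in X$ are pairwise disjoint.

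Let $D$ be the graph consisting of the vertices and edges of all the paths $P_x$ and $Q_x$. The paths $P_x$ avoid every $J_i$, and the paths $Q_x$ with $x\notin X_i$ avoid $H_i$. Therefore
$$V(D)\cap V(J_i)=Y_i,\quad\text{and every vertex of }Y_i\text{ has degree }1\text{ in }D.\tag{2}$$

**Step 3: making the connections disjoint.** Divide each $Y_i$ into $2s$ pairs. For each pair, add to $D$ a new vertex adjacent to its two members. Call the resulting graph $D^+$, let $S$ be the set of the $132s$ new vertices, and let $T=V(D)\cap V(H_0)$.

Each $x\in X$ gives a walk from $S$ to $T$ in $D^+$: start at the new vertex adjacent to the first vertex of $Q_x$, follow $Q_x$, and then follow $P_x$. Every vertex of $D^+$ lies on at most two of these $264s$ walks. Indeed, a new vertex lies on exactly two, and any other vertex lies on at most one of the paths $Q_x$ and at most one of the paths $P_x$.

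A set meeting all these walks thus has at least $132s=|S|$ vertices. By Menger's theorem, $D^+$ has $|S|$ disjoint $S$–$T$ paths. Delete their first vertices. We obtain a family $\mathcal R$ of $132s$ disjoint paths in $D$, exactly $2s$ of which start in each $Y_i$. Each of them meets $H_0$ only in its last vertex. By (2), each meets $J_1\cup\dots\cup J_{66}$ only in its first vertex.

**Step 4: assembly.** Divide a set of $12s$ labels into $12$ blocks of size $s$, and let $\Lambda_1,\dots,\Lambda_{66}$ be the unions of two distinct blocks. Each $\Lambda_i$ has $2s$ labels, and any two labels lie together in some $\Lambda_i$.

Label the $2s$ paths of $\mathcal R$ that start in $J_i$ bijectively with $\Lambda_i$. Since $J_i$ is $2s$-connected and has a $K_{4s}$ minor, (C) gives a $K_{2s}$ model in $J_i$ rooted at the first vertices of these paths. Give each branch set the label of the path that starts in it.

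The paths of $\mathcal R$ end in $132s$ distinct vertices of the $1320s$-connected graph $H_0$. By (D′), there are disjoint connected subgraphs $F_\lambda$ of $H_0$, one for each label $\lambda$, such that $F_\lambda$ contains the last vertices of all paths labelled $\lambda$.

Let $B_\lambda$ be the union of $F_\lambda$ with all paths and branch sets labelled $\lambda$.

- Each $B_\lambda$ is connected, since each of its branch sets is joined to $F_\lambda$ by one of its paths.
- The $B_\lambda$ are disjoint. The paths of $\mathcal R$ are disjoint and meet $H_0\cup J_1\cup\dots\cup J_{66}$ only in their ends, and these ends lie in pieces with the same label as the path.
- Any two of them, $B_\lambda$ and $B_\mu$, are joined by an edge of $J_i$, where $i$ is chosen so that $\lambda,\mu\in\Lambda_i$.

So the $B_\lambda$ form a $K_{12s}$ model in $G$. ∎

## 5. Proof of Theorem 1

We prove the following for $s=1,3,9,\dots$ by induction:
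$$\text{every graph of chromatic number at least }10^4s\text{ has a }K_{4s}\text{ minor.}\tag{3}$$
For $s=1$ this holds because every graph of chromatic number at least $4$ has a $K_4$ minor [3, 7].

Assume (3) for $s$, and suppose that it fails for $3s$. Then some graph $G$ has $\chi(G)\ge 30000s$ and no $K_{12s}$ minor. Put $k=1320s$. By (B), $G$ has a $k$-connected subgraph $G'$ with
$$\chi(G')\ge 30000s-2k=27360s.$$

By (A), $\chi_f(G')\le 24s$. Since $\ln(4\cdot67)<6$, we may apply Lemma 2 to $G'$ with $r=67$ and $\ell=144s$. This gives $67$ disjoint subgraphs of $G'$, each of chromatic number at least
$$\frac{27360s-144s}{2}=13608s\ge 4k.$$
By (B), each of them contains a $k$-connected subgraph of chromatic number at least
$$13608s-2k=10968s\ge 10^4s+532s.$$
Lemma 3, with $c=10^4s$, now gives a $K_{12s}$ minor in $G'$. This contradiction proves (3).

Finally, let $G$ be any graph with at least one vertex, and let $s$ be the largest power of $3$ with $s\le h(G)$. Then $h(G)<3s$, so $G$ has no $K_{4s}$ minor. By (3),
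$$\chi(G)<10^4s\le10^4\,h(G).\qquad∎$$

## References

1. B. Bollobás and A. Thomason, Highly linked graphs, *Combinatorica* 16 (1996), 313–320.
2. M. Delcourt and L. Postle, Reducing linear Hadwiger's conjecture to coloring small graphs, *J. Amer. Math. Soc.* 38 (2025), 481–507.
3. G. A. Dirac, A property of 4-chromatic graphs and some remarks on critical graphs, *J. London Math. Soc.* 27 (1952), 85–92.
4. U. Feige, On maximizing welfare when utility functions are subadditive, *SIAM J. Comput.* 39 (2009), 122–142.
5. A. Girão and B. Narayanan, Subgraphs of large connectivity and chromatic number, *Bull. London Math. Soc.* 54 (2022), 868–875.
6. Y. Gu and R. Xu, A shorter proof of the linear list Hadwiger conjecture, arXiv:2610.01946 (2026).
7. H. Hadwiger, Über eine Klassifikation der Streckenkomplexe, *Vierteljschr. Naturforsch. Ges. Zürich* 88 (1943), 133–142.
8. K. Kawarabayashi, On the connectivity of minimum and minimal counterexamples to Hadwiger's Conjecture, *J. Combin. Theory Ser. B* 97 (2007), 144–150.
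9. A. V. Kostochka, Lower bound of the Hadwiger number of graphs by their average degree, *Combinatorica* 4 (1984), 307–316.
10. C.-H. Liu and J. Luo, Beyond halfway to Hadwiger's conjecture, arXiv:2609.06867 (2026).
11. T. H. Nguyen, Highly connected subgraphs with large chromatic number, *SIAM J. Discrete Math.* 38 (2024); arXiv:2206.00561.
12. S. Norin, L. Postle and Z.-X. Song, Breaking the degeneracy barrier for coloring graphs with no $K_t$ minor, *Adv. Math.* 422 (2023), 109020.
13. S. Norin and R. Steiner, A proof of the linear Hadwiger conjecture, arXiv preprint, October 2026.
14. OpenAI, A counterexample to Hadwiger's conjecture, preprint (2026), github.com/openai/math.
15. OpenAI, A linear list-coloring bound in terms of the Hadwiger number, preprint (2026), github.com/openai/math.
16. L. Postle and D. R. Wood, Every $K_{t+1}$-minor-free graph is $200t$-colourable, arXiv:2612.07294, version dated 7 December 2026; listed as "Every $K_{t+1}$-minor-free graph is $30t$-colourable".
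17. B. Reed and P. Seymour, Fractional colouring and Hadwiger's conjecture, *J. Combin. Theory Ser. B* 74 (1998), 147–152.
18. N. Robertson and P. D. Seymour, Graph minors XIII: The disjoint paths problem, *J. Combin. Theory Ser. B* 63 (1995), 65–110.
19. R. Thomas and P. Wollan, An improved linear edge bound for graph linkages, *European J. Combin.* 26 (2005), 309–324.
20. A. Thomason, An extremal function for contractions of graphs, *Math. Proc. Cambridge Philos. Soc.* 95 (1984), 261–265.
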